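\documentclass[runningheads,a4paper]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage{times}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prog}{\mathcal{P}}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\dig}[1]{[\![-#1,#1]\!]}
\newcommand{\sink}{\mathsf{sink}}
\newcommand{\hold}{\mathsf{hold}}

\title{Inclusion of Discounted-Sum Automata Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
A discounted-sum automaton assigns to a word the largest value
$\sum_i\lambda^i d_i$ among the weight sequences of its paths. Universality,
inclusion and equivalence of these automata are decidable when $1/\lambda$ is an
integer. For the other rational discount factors, the question goes back to
Chatterjee, Doyen and Henzinger in 2008. We prove that the three problems are
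undecidable for every such factor, over finite and over infinite words, and
already for linearly ambiguous automata. The proof rests on a generic condition
under which discounted sums can simulate programs over the reals. We also apply
it to discounted-sum games, and obtain undecidability both for several objectives
under perfect information and for one objective under partial observation.
Finally, we classify all real discount factors: each of these problems is
decidable if and only if $1/\lambda$ is a Pisot number.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Motivations}
Adding outputs to non-deterministic automata usually makes it impossible to
compare them. Inclusion is undecidable for transducers~\cite{Gri68} and for
automata that sum integer weights~\cite{Kro94}. This is a main reason for studying
subclasses such as the functional, finite-valued or determinisable automata.
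Filiot, Mazzocchi and Raskin~\cite{FMR18} designed a logic of structural patterns
that recognises such subclasses in both models, and they name discounted sums as a
next case to examine.

For discounted sums, however, a more basic question has had no answer: is any
restriction needed at all? In this model, the weight met at position $i$ is
multiplied by $\lambda^i$, for a fixed \emph{discount factor} $0<\lambda<1$.
Chatterjee, Doyen and Henzinger~\cite{CDH10} left universality, inclusion and
equivalence open. They are decidable when $1/\lambda$ is an integer~\cite{BH14},
and for functional automata~\cite{FGR15,BHO15}. To our knowledge, they have
remained open for general automata with any other rational factor, such as $2/3$
or $0.99$.

There are obstacles on both sides. Decision procedures run into the \emph{target
discounted-sum problem}, which is tied to open questions on expansions of numbers
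in non-integer bases~\cite{BHO15}. Undecidability proofs run into the discounting
itself. The usual encodings store a counter as a sum of weights, and need an
increment made early to cancel a decrement made much later. Here the two have very
different sizes. Indeed, discounted-sum automata can be approximated to any
additive precision by deterministic ones~\cite{BH14}.

\paragraph{Contributions}
We settle the question for every discount factor. Recall that a \emph{Pisot
number} is a real algebraic integer greater than $1$ whose other conjugates all
have modulus less than $1$. The rational Pisot numbers are the integers
$2,3,4,\dots$

\begin{theorem}\label{thm:main}
Fix a real number $0<\lambda<1$. If $1/\lambda$ is a Pisot number, then all the
following problems are decidable. Otherwise, all of them are undecidable.
\begin{enumerate}
\item Universality, strict universality, inclusion and equivalence of
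discounted-sum automata, over finite words and over infinite words.
\item The strict and non-strict threshold problems for multi-dimensional
discounted-sum games with perfect information.
\item The strict and non-strict threshold problems for one-dimensional
discounted-sum games with partial observation.
\end{enumerate}
In particular, for rational $\lambda$, these problems are decidable exactly when
$1/\lambda$ is an integer.
\end{theorem}

The new part is undecidability. For universality, inclusion and equivalence, it
holds for complete, linearly ambiguous automata, and the smaller automaton of the
inclusion can be the constant $0$. For every rational $\lambda>1/2$, the weights
$-1,0,1$ suffice. More generally, we determine the exact range of weights at which
universality with threshold $0$ becomes undecidable (Theorem~\ref{thm:sharp}).

The idea is as follows. In an integer base, the value of a block of digits is a
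multiple of the weight of its last position. In a base such as $3/2$, the digits
can almost cancel and leave a remainder as small as we please. A block placed early
in a word can therefore hold a number on the scale of the \emph{last} position of
the whole word. We build words from right to left, and make each block precise
enough to compensate for the discounting over everything that follows it. All
blocks then hold numbers on one common scale, and a path can add and compare them
as if there were no discounting. These numbers are only approximate, so we
simulate programs whose tests are strict linear inequalities. Such programs already
have an undecidable acceptance problem.

For rational factors, the only external result used in the undecidability proofs
is the undecidability of emptiness for probabilistic automata. For real factors and
for the optimal weights, we also use a theorem of Feng~\cite{Fen16}.

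\paragraph{Related works}
The closest result is due to Boker and Hefetz~\cite{BHe23}. They prove that
comparison is undecidable when each transition carries its own integral discount
factor, and they leave open the case of a single non-integral factor. In their
model, different paths can be discounted at different speeds, which is impossible
here. We borrow the scheme of one path per possible error from the undecidability
proof for sum-automata in~\cite{ABK22}.

The decidable half of Theorem~\ref{thm:main} follows known lines, and we prove it
for completeness. It uses the finite-state arithmetic of Pisot bases~\cite{BF94}
in the manner of comparator automata~\cite{BCV18}. Boker~\cite{Bok24} has studied
automata with real discount factors and the good behaviour of Pisot bases.

For games, the case of one dimension and perfect information is
classical~\cite{ZP96}. Degorre et al.~\cite{DDGRT10} prove undecidability under
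partial observation for mean-payoff objectives, and for energy objectives with
unknown initial credit. Several discounted objectives are considered
in~\cite{CFW13}, where the decidability result for pure strategies on graphs
assumes factors of the form $1/n$.

Finally, the density of sums of powers with bounded digits is a classical
topic~\cite{EK98,Fen16}, and our Lemma~\ref{lem:rational} is a variant of rational
base numeration~\cite{AFS08}. That density can destroy tameness is also a familiar
theme for expansions of the ordered real line~\cite{HT14}, where full first-order
quantification is available.

\section{Finite Automata with Discounted Outputs}\label{sec:prelim}

Throughout the paper, $\lambda\in(0,1)$ is a fixed real number and
$\beta=1/\lambda$ is called the \emph{base}. Positions in words start at $0$. We
write $\dig{D}$ for the set of integers between $-D$ and $D$. The \emph{discounted
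sum} of a finite or infinite bounded sequence is
$\DS(d_0d_1\dots)=\sum_i\lambda^i d_i$.

\begin{definition}[Discounted-sum automata]
A \emph{discounted-sum automaton} over a finite alphabet $\Lambda$ is a tuple
$A=\langle Q,I,F,\Delta,\gamma\rangle$, with a finite set $Q$ of states, initial
states $I\subseteq Q$, final states $F\subseteq Q$, transitions
$\Delta\subseteq Q\times\Lambda\times Q$, and weights $\gamma\colon\Delta\to\Z$.
\end{definition}

The \emph{value} of a path is the discounted sum of its weights. A finite path is
\emph{accepting} if it leads from $I$ to $F$, and an infinite path is accepting if
it starts in $I$. For a finite or infinite word $w$, we let $A(w)$ be the largest
value of an accepting path on $w$, and $-\infty$ if there is none. For infinite $w$
the maximum exists, because the accepting paths form a compact set on which the
value is continuous.

The automaton is \emph{complete} if $I\neq\varnothing$, $F=Q$, and every state has
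a transition on every letter. It is \emph{linearly ambiguous} if words of length
$n$ have $O(n)$ accepting paths.

Other common conventions give the same problems. Rational weights can be scaled to
integers, and negating the weights turns the maximum into a minimum. On non-empty
words, several initial states can be replaced by a fresh one that copies their
outgoing transitions, keeping the heaviest of any parallel transitions.

\paragraph{Decision problems}
Each problem below has a version in which $w$ ranges over $\Lambda^+$, and one in
which it ranges over $\Lambda^\omega$. The factor $\lambda$ is not part of the input.
\begin{itemize}
\item \emph{Universality}: given $A$ and $\nu\in\Q$, is $A(w)\geq\nu$ for all $w$?
\item \emph{Strict universality}: given $A$ and $\nu\in\Q$, is $A(w)>\nu$ for all $w$?
\item \emph{Inclusion}: given $A$ and $B$, is $A(w)\leq B(w)$ for all $w$?
\item \emph{Equivalence}: given $A$ and $B$, is $A(w)=B(w)$ for all $w$?
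\end{itemize}

\paragraph{Values of blocks}
For an integer $D\geq1$, let
\[
Y_D=\Big\{\sum_{i=0}^{n}\delta_i\beta^i \;\Big|\; n\geq0,\
\delta_0,\dots,\delta_n\in\dig{D}\Big\}.
\]
These are the values of the blocks $\delta_n\dots\delta_0$, when the weight of the
last position of the block is taken as the unit.

\begin{example}
If $\beta$ is an integer, then $Y_D\subseteq\Z$. If $\beta=3/2$, then the block
$1,-2,1$ has value $\beta^2-2\beta+1=1/4$. Wherever it is placed, it contributes a
quarter of what a single $1$ at its last position would contribute.
\end{example}

\begin{lemma}\label{lem:rational}
Let $\beta=p/q$ with $p,q$ coprime and $q\geq2$. Then $Y_{p-1}$ contains $a/q^n$
for all $a\in\Z$ and $n\geq0$. In particular, it is dense in $\R$.
\end{lemma}

\begin{proof}
Write $Y=Y_{p-1}$. We have $0\in Y$, and $\delta+\beta y'\in Y$ whenever $y'\in Y$
and $\delta\in\dig{(p-1)}$.

Let $y$ be a non-zero integer, and let $\delta$ be its remainder modulo $p$, taken
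with the sign of $y$. Then $y=\delta+\beta y'$ for the integer $y'=q(y-\delta)/p$,
and $|y'|<|y|$. By induction on $|y|$, all integers belong to $Y$.

Now let $y=a/q^n$ with $n\geq1$. As $q$ is invertible modulo $p$, there are
$\delta\in\{0,\dots,p-1\}$ and $a'\in\Z$ with $a-\delta q^n=pa'$. Then
$y=\delta+\beta a'/q^{n-1}$, and we conclude by induction on $n$. \qed
\end{proof}

For arbitrary real bases, the exact answer is known.

\begin{theorem}[Feng~\cite{Fen16}]\label{thm:feng}
The set $Y_D$ is dense in $\R$ if and only if $\beta<D+1$ and $\beta$ is not a
Pisot number.
\end{theorem}

\section{Programs with Linear Tests}\label{sec:programs}

All our reductions start from the following model, in which discounting plays no
role. A program guesses real numbers and checks strict homogeneous inequalities
between them.

\begin{definition}[Programs]
A \emph{program} $\Prog$ consists of
\begin{itemize}
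\item a finite set $X$ of variables;
\item a finite directed graph with states $S$ and edges $E$, an initial state $s_0$
and a final state $s_f$, in which every state has an outgoing edge;
\item for each state $s$, a set $V(s)\subseteq X$ of variables that are \emph{free}
in $s$, with $V(s_f)=X$;
\item for some of the edges, a \emph{test}, which is a linear form
$\ell=\sum_{x\in X}\ell_x\,x$ with all $\ell_x\in\{-1,0,1\}$.
\end{itemize}
\end{definition}

The requirement on outgoing edges is harmless, since self-loops without a test can
always be added.

\paragraph{Semantics}
A configuration is a pair $(s,\mu)\in S\times\R^X$. There are two kinds of steps.
An \emph{update} adds an arbitrary real number to one variable of $V(s)$. A
\emph{move} follows an edge leaving $s$ and keeps $\mu$ unchanged. If the edge has
a test $\ell$, the move is allowed only when $\ell(\mu)>0$. The program
\emph{accepts} if some execution from $(s_0,\mathbf{0})$ reaches the state $s_f$.

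\begin{lemma}\label{lem:programs}
It is undecidable whether a given program accepts.
\end{lemma}

\begin{proof}
Consider a probabilistic automaton, given by rational stochastic matrices $P_a$, an
initial state and a set of accepting states. It is undecidable whether some word is
accepted with probability greater than $1/2$~\cite{Paz71,GO10}.

We first pass to matrices with entries $0$ and $1$. Let $n$ be a common denominator
of the probabilities, and replace each state by $n$ copies. Let $M_a$ have entry $1$
from every copy of $i$ to each of the first $nP_a(i,j)$ copies of $j$, and entry $0$
elsewhere. Let $\mathbf{e}$ be the unit row vector of the first copy of the initial
state. For a word $u$, write $M_u$ for the corresponding product. By induction on
$u$, the entries of $\mathbf{e}M_u$ at the copies of $j$ add up to $n^{|u|}$ times
the probability of reaching $j$ on $u$. Let $\mathbf{g}$ be the characteristic
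column vector of the copies of accepting states, and $\mathbf{h}$ that of the
remaining copies. Then $u$ is accepted with probability greater than $1/2$ if and
only if
\begin{equation}\label{eq:pfa}
\mathbf{e}M_u\mathbf{g}>\mathbf{e}M_u\mathbf{h}.
\end{equation}

The program has a variable $z$ and four row vectors of variables
$\mathbf{x},\mathbf{y},\mathbf{x}',\mathbf{y}'$. It runs as follows.
\begin{enumerate}
\item Guess $z,\mathbf{x},\mathbf{y}$. Check $z>0$, $\mathbf{x}<z\mathbf{e}$ and
$\mathbf{y}>z\mathbf{e}$.
\item Repeat any number of times:
  \begin{enumerate}
  \item choose a letter $a$;
  \item guess $\mathbf{x}',\mathbf{y}'$, and check $\mathbf{x}'<\mathbf{x}M_a$ and
  $\mathbf{y}'>\mathbf{y}M_a$;
  \item guess $\mathbf{x},\mathbf{y}$, and check $\mathbf{x}<\mathbf{x}'$ and
  $\mathbf{y}>\mathbf{y}'$.
  \end{enumerate}
\item Check $\mathbf{x}\mathbf{g}>\mathbf{y}\mathbf{h}$, and go to $s_f$.
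\end{enumerate}
Each guess is a state in which exactly the listed variables are free. Each vector
inequality is checked coordinate by coordinate, along a sequence of edges whose
intermediate states have no free variable. All coefficients belong to $\{-1,0,1\}$.

The matrices are non-negative. So after the loop has been executed with the letters
of $u$, we have $\mathbf{x}\leq z\,\mathbf{e}M_u\leq\mathbf{y}$. As $z>0$, the last
check implies~\eqref{eq:pfa}.

Conversely, let $u$ satisfy~\eqref{eq:pfa}. Take $z=1$, choose the letters of $u$,
and guess every other value at distance $\varepsilon>0$ from its bound, on the
permitted side. When $\varepsilon$ tends to $0$, the final vectors $\mathbf{x}$ and
$\mathbf{y}$ both tend to $\mathbf{e}M_u$. Hence the last check succeeds for small
$\varepsilon$. \qed
\end{proof}

\section{Simulation by Discounted Sums}\label{sec:simulation}

We now give a sufficient condition under which the executions of a program can be
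written as words, with the variables stored as discounted sums. The next two
sections apply it to automata and to games. Fix a program $\Prog$ and an integer
$D\geq1$. Let $L$ be the finite set of linear forms consisting of the zero form, the
tests of $\Prog$, and their opposites.

\paragraph{Traces}
We use the alphabet
\[
\Lambda=(X\times\dig{D})\ \cup\ E\ \cup\ \{\#\},
\]
and call the letters $(x,\delta)$ \emph{digits}. The letters \emph{enabled} in a
state $s$ of $\Prog$ are
\begin{itemize}
\item the digits $(x,\delta)$ with $x\in V(s)$, which leave the state unchanged;
\item the edges leaving $s$, which lead to their target;
\item the end marker $\#$, if $s=s_f$.
\end{itemize}
A \emph{trace} is a word that starts from $s_0$, uses only enabled letters, and ends
with its only occurrence of $\#$. The traces form a regular language, since this
definition ignores the outcome of the tests.

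A word $w=w_0w_1\dots$ over $\Lambda$ defines, after $t$ letters, the valuation
\[
\mu_t(x)=\sum_{\substack{i<t\\ w_i=(x,\delta)}}\delta\lambda^i .
\]
For a form $\ell$, the number $\ell(\mu_t)$ is thus the discounted sum obtained by
giving the weight $\ell_x\delta$ to each digit $(x,\delta)$ and the weight $0$ to all
other letters. For $\ell\in L$, these weights belong to $\dig{D}$.

\begin{definition}[Valid and robust traces]
Let $w$ be a trace, and let $T$ be the position of $\#$ in $w$. The trace is
\emph{valid} if $\ell(\mu_t)>0$ whenever $w_t$ is an edge with test $\ell$. It is
\emph{robust} if
\begin{enumerate}
\item $\ell(\mu_t)>\lambda^T$ whenever $w_t$ is an edge with test $\ell$, and
\item $|\ell(\mu_T)|<\lambda^T$ for all $\ell\in L$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:sim}
Assume that $Y_D$ is dense in $\R$. The following are equivalent:
(i) $\Prog$ accepts; (ii) $\Prog$ has a valid trace; (iii) $\Prog$ has a robust trace.
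\end{theorem}

\begin{proof}
A robust trace is valid. A valid trace describes an accepting execution, in which a
digit $(x,\delta)$ at position $t$ is the update that adds $\delta\lambda^t$ to $x$.
It remains to prove that (i) implies (iii).

Take an accepting execution. All variables are free in $s_f$, so we can extend it by
updates that bring every variable back to $0$. The tests are homogeneous, so we can
also multiply all updates by a positive constant and assume that every test passed
has value at least $2$. Let $N$ be the number of steps, and let $m_j$ be the
valuation after $j$ steps. Thus $m_0=m_N=\mathbf{0}$.

We define words $v_N,v_{N-1},\dots,v_1$, in this order. If step $j$ is a move, then
$v_j$ is the corresponding edge. Suppose that step $j$ adds $r$ to the variable $x$.
The length $R=|v_{j+1}\cdots v_N|$ is already known. Since $\beta^{R+1}Y_D$ is dense,
there are $\delta_0,\dots,\delta_n\in\dig{D}$ such that
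\begin{equation}\label{eq:block}
\Big|\sum_{i=0}^{n}\delta_i\beta^{R+1+i}-r\Big|<\frac1N .
\end{equation}
We let $v_j=(x,\delta_n)\cdots(x,\delta_1)(x,\delta_0)$.

The word $w=v_1\cdots v_N\#$ is a trace. Let $T=|v_1\cdots v_N|$. The letter
$(x,\delta_i)$ of the block $v_j$ above sits at position $T-R-1-i$, so it contributes
$\lambda^T\delta_i\beta^{R+1+i}$ to $x$. By~\eqref{eq:block}, the whole block adds
$\lambda^Tr'$ to $x$, for some $r'$ with $|r'-r|<1/N$. The factor $\lambda^T$ is the
same for all blocks.

There are at most $N$ blocks, each changes one variable, and the forms in $L$ have
coefficients in $\{-1,0,1\}$. Therefore, for $0\leq j\leq N$ and
$t=|v_1\cdots v_j|$,
\[
\big|\lambda^{-T}\ell(\mu_t)-\ell(m_j)\big|<1\qquad\text{for all }\ell\in L .
\]
If step $j+1$ is a move with test $\ell$, then $\ell(m_j)\geq2$, and so
$\ell(\mu_t)>\lambda^T$. For $j=N$ we get $|\ell(\mu_T)|<\lambda^T$. Hence $w$ is
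robust. \qed
\end{proof}

For games, we also need to bound the sums in the middle of a block. Fix an integer
$C\geq1+D/(1-\lambda)$.

\begin{lemma}\label{lem:bounded}
In a robust trace, $|\ell(\mu_t)|<C\lambda^t$ for all $\ell\in L$ and all $t\leq T$.
\end{lemma}

\begin{proof}
We have $|\ell(\mu_t)|\leq|\ell(\mu_T)|+D\sum_{t\leq i<T}\lambda^i
<\lambda^T+D\lambda^t/(1-\lambda)\leq C\lambda^t$. \qed
\end{proof}

\section{Undecidability for discounted-sum automata}\label{sec:automata}

We construct an automaton whose paths look for a reason to reject the input as a
valid trace. Its value can be negative only if no path finds one.

\begin{definition}[The automaton of a program]
The automaton $A_\Prog$ reads words over the alphabet $\Lambda$ of
Section~\ref{sec:simulation}. Its states are the states of $\Prog$, a state $c_\ell$
for each test $\ell$, and two states $\hold$ and $\sink$. The states $s_0$ and
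$c_\ell$ are initial, and all states are final. The transitions are as follows.
\begin{enumerate}
\item From a state $s$ of $\Prog$, an enabled digit or edge is followed with weight
$0$. An enabled $\#$ leads to $\sink$ with weight $-1$. A letter that is not enabled
leads to $\sink$ with weight $0$.
\item The state $c_\ell$ loops on each digit $(x,\delta)$ with weight
$-\ell_x\delta$, and on each edge with weight $0$. On an edge with test $\ell$, it
may also go to $\hold$ with weight $0$. On $\#$, it goes to $\sink$ with weight $-1$.
\item The state $\hold$ loops with weight $0$ on all letters but $\#$. On $\#$, it
goes to $\sink$ with weight $1$.
\item The state $\sink$ loops on all letters with weight $0$.
\end{enumerate}
\end{definition}

This automaton is complete and its weights belong to $\dig{D}$. Once the initial
state is chosen, the only non-determinism is the choice of when to enter $\hold$. So
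a word of length $n$ has at most $1+|L|+n$ accepting paths, and $A_\Prog$ is linearly
ambiguous.

\begin{theorem}\label{thm:automaton}
Assume that $Y_D$ is dense in $\R$.
\begin{enumerate}
\item If $\Prog$ accepts, then there is a trace $u$ such that $A_\Prog(uv)<0$ for
every finite or infinite word $v$.
\item If $\Prog$ does not accept, then $A_\Prog(w)\geq0$ for every finite or infinite
word $w$. The inequality is strict if $w$ begins with a trace.
\end{enumerate}
\end{theorem}

\begin{proof}
If $w$ does not begin with a trace, then the path from $s_0$ has only weights $0$, so
$A_\Prog(w)\geq0$.

Suppose that $w$ begins with a trace, whose end marker is at position $T$. All paths
are in $\sink$ after this position. Their values are exactly the following:
\[
\begin{array}{l@{\qquad}l}
-\lambda^T & \text{for the path from $s_0$,}\\[2pt]
-\ell(\mu_T)-\lambda^T & \text{for the path from $c_\ell$ that never enters $\hold$,}\\[2pt]
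\lambda^T-\ell(\mu_t) & \text{for each $t<T$ such that $w_t$ is an edge with test $\ell$.}
\end{array}
\]
If $\Prog$ accepts, then it has a robust trace by Theorem~\ref{thm:sim}, and for this
trace all these values are negative. If $\Prog$ does not accept, then no trace is
valid. So some test has $\ell(\mu_t)\leq0$, and the corresponding path has value at
least $\lambda^T>0$. \qed
\end{proof}

\begin{corollary}[of Lemma~\ref{lem:programs} and Theorem~\ref{thm:automaton}]
\label{cor:automata}
Assume that $Y_D$ is dense in $\R$. Universality, inclusion and equivalence are
undecidable, over finite and over infinite words, for complete and linearly ambiguous
automata with weights in $\dig{D}$. Strict universality is undecidable as well, over
finite and over infinite words. Over finite words, it remains so for complete automata.
\end{corollary}

\begin{proof}
Let $Z$ be the complete one-state automaton with all weights $0$. The disjoint union
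of $A_\Prog$ and $Z$ computes $\max(A_\Prog,0)$. By Theorem~\ref{thm:automaton}, each
of the following holds if and only if $\Prog$ does not accept: $A_\Prog$ is universal
for the threshold $0$; $Z$ is included in $A_\Prog$; the union is equivalent to
$A_\Prog$.

For strict universality, take the union of $A_\Prog$ with a deterministic automaton
that has value $1$ on the non-empty words that do not begin with a trace, and has no
path on the words that do. Such an automaton gives weight $1$ to the first letter and
$0$ to the others, and has no transition that completes a trace. The union is
strictly universal for the threshold $0$ if and only if $\Prog$ does not accept.

Over finite words, we can instead modify $A_\Prog$ and keep it complete. Give weight
$1$ to the transitions taken from a state of $\Prog$ on a letter that is not enabled.
On an enabled digit or edge, allow also a transition of weight $1$ to a new final
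state. From there, every letter leads to $\sink$ with weight $-K$, for an integer
$K>\beta$. Consider a non-empty finite word that does not begin with a trace. Either
the path from $s_0$ meets a letter that is not enabled, or it can enter the new state
on the last letter. In both cases the word gets a positive value. On a word that
begins with a trace, the added paths have values $\lambda^t(1-K\lambda)<0$, and the
other paths are unchanged. \qed
\end{proof}

By Lemma~\ref{lem:rational}, the corollary applies to every rational $\lambda$ whose
inverse is not an integer.

\section{Undecidability for discounted-sum games}\label{sec:games}

\begin{definition}[Discounted-sum games]
A \emph{game} of dimension $k$ is a complete automaton with weights in $\Z^k$,
together with a map that assigns an \emph{observation} to each state. Adam chooses an
initial state. In each round, Eve chooses a letter, and Adam chooses a transition on
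that letter from the current state. The \emph{payoff} is the discounted sum of the
weights of the resulting infinite path.
\end{definition}

A strategy of Eve is a function from the sequence of observations seen so far to the
next letter. The game has \emph{perfect information} if distinct states have distinct
observations. The \emph{non-strict} (resp.\ \emph{strict}) \emph{threshold problem}
asks whether Eve has a strategy ensuring that every coordinate of the payoff is at
least $0$ (resp.\ greater than $0$). All coordinates use the same factor $\lambda$.

The two problems need different reductions. For the strict one, Eve writes a trace
and Adam checks it. For the non-strict one we exchange their roles, and we use the
fact that a sum which stays of order $\lambda^t$ forever is exactly $0$.

\begin{theorem}\label{thm:games}
Assume that $Y_D$ is dense in $\R$ for some $D$. Both threshold problems are
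undecidable for games with perfect information.
\end{theorem}

\begin{proof}
Given $\Prog$, we build two games whose coordinates are indexed by $L$. In both, one
of the players spells a word over $\Lambda$ while the game follows the state of
$\Prog$, starting from $s_0$. A digit $(x,\delta)$ has weight $\ell_x\delta$ in
coordinate $\ell$, and an edge has weight $0$. So after $t$ letters, the sum
accumulated in coordinate $\ell$ is $\ell(\mu_t)$. To \emph{stop} with a given weight
means to take a transition with that weight into a sink, where all further weights
are $0$.

\smallskip\noindent\emph{The strict problem.}
Eve's letters are those of $\Lambda$. An enabled digit or edge is followed as above.
On an enabled edge with test $\ell$, Adam may instead stop, with weight $0$ in
coordinate $\ell$ and $C$ in all others. An enabled $\#$ stops with weight $C$ in all
coordinates. A letter that is not enabled stops with weight $0$.

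If $\Prog$ accepts, Eve spells a robust trace. Suppose that the game stops in round
$t$. The coordinates that receive $C$ end up positive by Lemma~\ref{lem:bounded}. If
Adam stopped on a test $\ell$, the remaining coordinate is $\ell(\mu_t)>0$. So Eve wins.

Conversely, take a winning strategy of Eve, and consider the play in which Adam never
chooses to stop. The coordinate of the zero form must become positive, so Eve spells
a trace. At each test $\ell$, in round $t$, Adam could have stopped with payoff
$\ell(\mu_t)$ in coordinate $\ell$. Hence $\ell(\mu_t)>0$. The trace is valid, and
$\Prog$ accepts by Theorem~\ref{thm:sim}.

\smallskip\noindent\emph{The non-strict problem.}
Now Adam spells the word, and the state also records his last letter. Fix an integer
$B\geq\beta(C+D)$. Eve has the following letters.
\begin{itemize}
\item $\mathsf{pass}$: Adam chooses an enabled letter. There is one, because every
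state of $\Prog$ has an outgoing edge. A digit or edge is followed as above, and $\#$
stops with weight $-1$ in all coordinates.
\item $\mathsf{object}$: if Adam's last letter was an edge with test $\ell$, the game
stops with weight $0$ in coordinate $-\ell$ and $B$ in all others. Otherwise it stops
with weight $-1$ in all coordinates.
\item $\mathsf{alarm}_\ell$, for $\ell\in L$: the game stops with weight $-C$ in
coordinate $\ell$ and $B$ in all others.
\end{itemize}
A stop with weight $-1$ in all coordinates is losing for Eve, because of the zero
form. We show that Eve wins if and only if $\Prog$ does \emph{not} accept.

If $\Prog$ accepts, Adam spells a robust trace. If Eve always passes, she loses when
$\#$ is played. If she objects to a test $\ell$ in round $t$, coordinate $-\ell$ ends
at $-\ell(\mu_t)=-\ell(\mu_{t-1})<0$. If she plays $\mathsf{alarm}_\ell$ in round
$t$, coordinate $\ell$ ends at $\ell(\mu_t)-C\lambda^t$, which is negative by
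Lemma~\ref{lem:bounded}. So she loses in every case.

If $\Prog$ does not accept, Eve plays as follows in round $t$. If
$\ell(\mu_t)\geq C\lambda^t$ for some $\ell\in L$, she plays $\mathsf{alarm}_\ell$.
Otherwise, if the last letter was an edge whose test $\ell$ has $\ell(\mu_t)\leq0$,
she objects. Otherwise she passes. In particular, she passes in round $0$. Since
$L=-L$, whenever she passes in round $t$ we have, for all $\ell\in L$,
\[
|\ell(\mu_t)|<C\lambda^t
\qquad\text{and hence}\qquad
|\ell(\mu_{t+1})|<(C+D)\lambda^t\leq B\lambda^{t+1}.
\]
So if she ever stops the game, all coordinates that receive $B$ end up non-negative,
and the remaining one is non-negative by her choice. Adam cannot play $\#$ after a
pass, as this would complete a valid trace, and there is none by
Theorem~\ref{thm:sim}. Finally, if the game never stops, then $\ell(\mu_t)$ tends to
$0$ for every $\ell$, and the payoff is $\mathbf{0}$. So Eve wins.

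Both problems are therefore undecidable by Lemma~\ref{lem:programs}. \qed
\end{proof}

\begin{corollary}[of Theorem~\ref{thm:games}]\label{cor:partial}
Under the same assumption, both threshold problems are undecidable for games of
dimension $1$ with partial observation.
\end{corollary}

\begin{proof}
From a game of dimension $k$ with perfect information, make $k$ disjoint copies, and
keep only the $j$th coordinate of the weights in the $j$th copy. Adam chooses the copy
when he chooses the initial state. Eve observes the state but not the copy. She has
the same strategies in both games, and a strategy wins in all copies if and only if
it wins in all coordinates. \qed
\end{proof}

\section{A classification of discount factors}\label{sec:pisot}

By Theorem~\ref{thm:feng}, the results above apply to every base that is not a Pisot
number. For Pisot bases, comparing a discounted sum with a constant is a regular
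property, by the following standard argument (cf.~\cite{BF94,BCV18}).

\begin{lemma}\label{lem:pisot}
Let $\beta$ be a Pisot number. Given integers $H\geq1$ and $\nu$, the finite (resp.\
infinite) sequences over $\dig{H}$ whose discounted sum is at least $\nu$ form an
effectively regular (resp.\ $\omega$-regular) language. The same holds for sums
greater than $\nu$.
\end{lemma}

\begin{proof}
For a sequence $d_0d_1\dots$, let $r_0=-\nu$ and $r_{t+1}=\beta(r_t+d_t)$. Then
\[
\DS(d_0d_1\dots)-\nu=\lambda^t\big(r_t+\DS(d_td_{t+1}\dots)\big).
\]
Put $G=H/(1-\lambda)$. If $|r_t|>G$, the left-hand side has the sign of $r_t$, whatever
the remaining digits are. If an infinite sequence has $|r_t|\leq G$ for all $t$, its
sum is $\nu$. For a sequence of length $t$, the sign is that of $r_t$.

Each $r_t$ is an algebraic integer of $\Q(\beta)$. For every embedding $\sigma$ of this
field other than the identity, $|\sigma(\beta)|<1$, and so
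$|\sigma(r_t)|\leq|\nu|+H/(1-|\sigma(\beta)|)$. Only finitely many algebraic integers
of $\Q(\beta)$ satisfy these bounds together with $|r_t|\leq G$. A deterministic
finite automaton can therefore store $r_t$ while $|r_t|\leq G$, and afterwards keep
only its sign. Its reachable states can be computed by exact arithmetic in
$\Q(\beta)$. \qed
\end{proof}

\begin{theorem}\label{thm:decidable}
If $\beta$ is a Pisot number, all the problems of Theorem~\ref{thm:main} are decidable.
\end{theorem}

\begin{proof}
After scaling, the threshold $\nu$ is an integer. By Lemma~\ref{lem:pisot}, the words
having an accepting path of value at least $\nu$ (resp.\ greater than $\nu$) form an
effectively regular or $\omega$-regular language. This decides universality and
strict universality.

Inclusion of $A$ in $B$ says that every accepting path of $A$ is matched by an
accepting path of $B$ on the same word, such that the weights of $B$ minus those of $A$
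have a non-negative discounted sum. By Lemma~\ref{lem:pisot}, the paths of $A$ that are
matched form an effectively regular or $\omega$-regular language. This decides
inclusion, and hence equivalence.

In a game, the plays that are winning for Eve form an $\omega$-regular language, again
by Lemma~\ref{lem:pisot}. So do the sequences of observations and letters with which no
losing play is consistent. Eve wins if and only if she can enforce such a sequence when
she chooses the letters and Adam chooses the observations. This is decidable by the
theorem of B\"uchi and Landweber~\cite{BL69}. \qed
\end{proof}

Theorem~\ref{thm:main} now follows from Theorems~\ref{thm:feng}, \ref{thm:games}
and~\ref{thm:decidable} and Corollaries~\ref{cor:automata} and~\ref{cor:partial}. The
range of weights used in our reduction cannot be reduced.

\begin{theorem}\label{thm:sharp}
Fix $\lambda$ and $D\geq1$. Universality with threshold $0$, for automata with weights
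in $\dig{D}$, is undecidable if and only if $\beta<D+1$ and $\beta$ is not a Pisot
number. This holds over finite words and over infinite words.
\end{theorem}

\begin{proof}
Under these two conditions, $Y_D$ is dense by Theorem~\ref{thm:feng}, and the reduction
of Corollary~\ref{cor:automata} uses the threshold $0$. If $\beta$ is a Pisot number,
which includes the case $\beta=D+1$, Theorem~\ref{thm:decidable} applies. If
$\beta>D+1$, then $D\sum_{i\geq1}\lambda^i=D/(\beta-1)<1$. The value of a path then has
the sign of its first non-zero weight, so the words having a path of non-negative value
form an effectively regular or $\omega$-regular language. \qed
\end{proof}

\section{Extensions and Future Work}

Our results carry over to two common variants of the definitions. First, negative
weights are not needed for inclusion and equivalence, since adding a constant to all
weights of both automata preserves these properties. For a rational $\lambda>1/2$, the
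weights $0,1,2$ thus suffice. Second, games are often played on graphs where the
players move in turn and every move is discounted. If $\beta$ is rational and not an
integer, then so is $\beta^2$. We can apply Theorem~\ref{thm:games} to $\lambda^2$ and
split each round into a move of Eve, of weight $0$, and a move of Adam. This multiplies
the payoff by $\lambda$, so undecidability holds in that model too.

We do not settle the target discounted-sum problem~\cite{BHO15}, which asks whether
some infinite sequence over two given weights has a given discounted sum. One case of
strict universality also remains: that of \emph{complete} automata over
\emph{infinite} words, where our reduction uses a path that can block. This case
contains the complement of the target problem, because a complete automaton with two
paths per word can compute the distance between a discounted sum and the target.

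Two further questions concern the kind of subclasses studied in~\cite{FMR18}.
Inclusion is decidable for functional automata and undecidable under linear ambiguity,
and our proof does not cover the finitely ambiguous automata in between.
Determinisability is decidable for integer bases~\cite{AD24}, and our reduction says
nothing about it for the other rational bases.

\end{document}
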